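\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\dv}{\operatorname{div}}

\numberwithin{equation}{section}

\begin{document}
\title[Non-birational companions]{Everywhere locally isomorphic surfaces with infinitely many function fields}
\author{Claude}
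\date{Autonomous unpublished manuscript}

\begin{abstract}
A companion of a projective variety $X$ over a number field $k$ is a variety over $k$ that becomes isomorphic to $X$ over every completion. Mazur's finiteness conjecture predicts that $X$ has finitely many companions. We show that finiteness fails even if companions are only counted up to birational equivalence: over every number field, there is a smooth projective surface with infinitely many pairwise non-birational companions. The proof combines the birational geometry of Ch\^atelet surfaces with a construction of automorphisms of rational surfaces with prescribed jets.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Forms and companions}
Let $k$ be a number field and, for every place $v$ of $k$, finite or infinite, let $k_v$ be the completion. Varieties are geometrically integral. Isomorphisms and birational maps are defined over the ground field unless another field is named.

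Let $X$ be a projective variety over $k$. Following Mazur \cite{Maz93}, we call a variety $X'$ over $k$ a \emph{companion} of $X$ if $X'_{k_v}\simeq X_{k_v}$ for every $v$. A fundamental theorem of Borel and Serre \cite{BS64} implies that $X$ has finitely many companions up to isomorphism when its automorphism group scheme is a linear algebraic group. For an elliptic curve, regarded as a curve of genus one, the same conclusion contains the finiteness of the Tate--Shafarevich group. Mazur, working over $\Q$, proposed that finiteness should hold for all projective varieties, so that the local-global principle for isomorphism would always be valid ``up to finite obstruction''.

Apart from the Tate--Shafarevich conjecture, the difficulty lies in the group of components of the automorphism group. This group is now known to behave badly. Lesieutre \cite{Les18} found a smooth projective variety whose automorphism group is discrete and not finitely generated, and which has infinitely many real forms. Surfaces with infinitely many real forms were then constructed in \cite{DO19}, and rational ones in \cite{DOY23}.

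\subsection{Companions and their function fields}
The examples just mentioned are obtained by blowing up well chosen centres on a variety with many automorphisms. Changing the centre of a blow-up does not change the function field. One may therefore hope that such phenomena disappear in the birational category, and that the following weak form of Mazur's conjecture holds.

\begin{question}\label{qu:main}
Do the companions of a smooth projective variety over $k$ fall into finitely many birational equivalence classes?
\end{question}

For curves, a positive answer follows from the Tate--Shafarevich conjecture (see Section \ref{sec:minimal}). Our main result is that the answer is negative in every other positive dimension and over every number field.

\begin{theorem}\label{thm:main}
Let $k$ be a number field and let $d\geq 2$. There is a smooth projective variety of dimension $d$ over $k$ with infinitely many pairwise non-birational companions. If $d=2$, these can be chosen to have a $k$-point and to be rational over every completion of $k$.
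\end{theorem}

The theorem is unconditional. Note that the companions of $X$ are all isomorphic over $\overline k$, and that they have good reduction wherever $X$ does.

\subsection{A family of Ch\^atelet surfaces}\label{sec:chatelet}
To explain the strategy, we describe the function fields that occur for $k=\Q$. It is classical that every completion of $\Q$ contains a square root of $13$, of $17$ or of $221=13\cdot 17$. For $c\in\Z$, consider the Ch\^atelet surface with affine equation
$$
S_c:\quad y^2-221z^2=(x^2-13)\big((x-c)^2-17\big).
$$
It is a conic bundle over the $x$-line with four degenerate geometric fibres. The $j$-invariant of these four points is a birational invariant of $S_c$ over $\Q$, so the $S_c$ give infinitely many function fields. On the other hand, $S_c$ is rational over each of the three quadratic subfields of $\Q(\sqrt{13},\sqrt{17})$, hence over every completion of $\Q$. Varieties which are everywhere locally rational without being rational are well known; see for instance \cite{FJ24}.

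The $S_c$ do not answer Question \ref{qu:main}, because they already fall into infinitely many isomorphism classes over $\overline\Q$. The real task is to blow them up in such a way that their local birational equivalences can be replaced by isomorphisms. Over each of the three quadratic fields, a small blow-up of $S_c$ is obtained from a surface independent of $c$ by blowing up points that are infinitely near to a fixed finite set. We blow up this fixed surface until it has enough automorphisms to move those infinitely near points from one value of $c$ to any other.

\subsection{Biquadratic extensions}
The construction uses nothing about the ground field except a biquadratic extension. Let $F$ be a field of characteristic zero, and let $K=F(\alpha,\beta)$ be an extension of degree four with $\alpha^2=a\in F$ and $\beta^2=b\in F$. For $c\in\Z$, let $S_c$ be the Ch\^atelet surface
\begin{equation}\label{eq:chatelet}
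y^2-abz^2=(x^2-a)\big((x-c)^2-b\big),
\end{equation}
and let $j(c)$ be the $j$-invariant of the four points $\pm\alpha,\ c\pm\beta$. One of their cross-ratios is
\begin{equation}\label{eq:crossratio}
\lambda(c)=\frac{c^2-(\alpha+\beta)^2}{c^2-(\alpha-\beta)^2},
\end{equation}
so $j$ takes each value at most twelve times. We will deduce Theorem \ref{thm:main} from the following more precise statement.

\begin{theorem}\label{thm:precise}
There are smooth projective surfaces $X_c$ over $F$, for $c\in\Z$, with $X_c$ birational to $S_c$, such that the following holds for every field extension $F'/F$.
\begin{enumerate}
\item If $K\otimes_FF'$ is not a field, then the $X_c$ are all isomorphic over $F'$, and they are rational over $F'$.
\item If $K\otimes_FF'$ is a field and $j(c)\neq j(c')$, then $X_c$ and $X_{c'}$ are not birational over $F'$.
\end{enumerate}
\end{theorem}

\subsection{A remark on the method}
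The strategy of Section \ref{sec:chatelet} appears to be circular. The blow-ups that create automorphisms over one quadratic field have to be respected by the automorphisms over the other two. This imposes new conditions on those automorphisms, which call for more blow-ups, and so on. Proposition \ref{prop:jets} breaks the circle. It realises jets of arbitrarily high order after blowing up a configuration of points which, however large it becomes, is itself sensitive only to jets of bounded order.

Three earlier ideas enter the construction. Blanc \cite{Bla08} observed that birational maps which fix a curve pointwise, and have their base points on it, can be made regular simultaneously. He works with a plane cubic, and we use the first infinitesimal neighbourhood of a conic. Studying a blow-up through the action of a discrete automorphism group on its centre is the method of \cite{Les18}. Finally, prescribing jets by composing shears is standard in the theory of automorphisms of affine space \cite{AL92,For99}.

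\section{Automorphisms with prescribed jets}
This section is devoted to Proposition \ref{prop:jets}, which will supply all the isomorphisms in Theorem \ref{thm:precise}. Throughout, $F$ is a field of characteristic zero.

\subsection{Statements}\label{sec:statements}
Let $M$ be a smooth projective surface over $F$ and let $P$ be a closed point, with maximal ideal $\fm_P$. A \emph{germ} at $P$ is an $F$-automorphism of $\Spec\widehat\cO_{M,P}$ that induces the identity on the residue field. For $m\geq1$, its \emph{$m$-jet} is the induced automorphism of $\Spec\cO_{M,P}/\fm_P^{m+1}$. We write $J^m_P$ for the group of $m$-jets whose linear part has determinant one. For a finite set $\Sigma$ of closed points, we put $J^m_\Sigma=\prod_{P\in\Sigma}J^m_P$.

A \emph{modification} of $M$ at $\Sigma$ is a morphism $Y\to M$ composed of blow-ups of closed points lying over $\Sigma$, considered up to isomorphism over $M$. The points infinitely near to $P$ depend only on $\widehat\cO_{M,P}$. Hence a modification can be prescribed separately at each point of $\Sigma$, and it can be transported by a germ, or by any isomorphism of completed local rings.

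\begin{definition}
A modification at $P$ is \emph{$m$-determined} if, over $\overline F$, it is preserved by every germ with trivial $m$-jet at every point above $P$.
\end{definition}

Two germs with the same $m$-jet carry an $m$-determined modification to the same modification. For a point $O\in M(F)$ and a finite set $\Sigma\subseteq M\smallsetminus\{O\}$ of closed points, consider the following condition.
\begin{enumerate}
\item[$(*)$] There is a birational map $\mu\colon M\dashrightarrow\PP^2$ which is regular on $M\smallsetminus\{O\}$, is a local isomorphism at the points of $\Sigma$, and whose inverse contracts a line to $O$.
\end{enumerate}

\begin{proposition}\label{prop:jets}
Assume that $(M,O,\Sigma)$ satisfies $(*)$. Then there is an integer $m_0\geq 1$ with the following property. For every $m\geq1$ and every finitely generated subgroup $\Gamma\subseteq J^m_\Sigma$, there is an $m_0$-determined modification $Y\to M$ at $O$ such that every element of $\Gamma$ is induced by an automorphism of $Y$ fixing the points of $\Sigma$.
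\end{proposition}

The essential point is that $m_0$ depends neither on $m$ nor on $\Gamma$. We will deduce this from a statement about the plane. For a smooth curve $C$ on a surface, $2C$ denotes the closed subscheme defined by the square of its ideal.

\begin{proposition}\label{prop:plane}
Let $C\subseteq\PP^2_F$ be a smooth conic with a rational point and let $\Sigma$ be a finite set of closed points of $\PP^2$. Let $\Gamma\subseteq J^m_\Sigma$ be a finitely generated subgroup whose components at the points of $\Sigma\cap C$ are trivial. Then there is a finite subscheme $Z\subseteq 2C$, disjoint from $\Sigma$, such that every element of $\Gamma$ is induced by an automorphism of $\Bl_Z\PP^2$ fixing the points of $\Sigma$.
\end{proposition}

\subsection{Shears}\label{sec:shears}
Let $C$, $\Sigma$ and $m$ be as in Proposition \ref{prop:plane}. Since $C(F)$ is infinite, we can choose distinct points $q_1,q_2,q_3\in C(F)\smallsetminus\Sigma$ such that no $q_i$ lies on a line joining two geometric points of $\Sigma$, and no line $\ell_{ij}=\overline{q_iq_j}$ meets $\Sigma$. Projection from $q_i$ gives a $\PP^1$-bundle
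$$\pi_i\colon \Bl_{q_i}\PP^2\longrightarrow\PP^1 .$$
It maps $\Sigma$ isomorphically onto its image, and the strict transform of $C$ is a section. We use this section to identify the base of $\pi_i$ with $C$.

Write this bundle as the bundle of lines in a vector bundle $V$ of rank two, and let $L\subseteq V$ be the line subbundle corresponding to $C$. A rational section $\varphi$ of the line bundle $\mathcal Hom(V/L,L)$ defines a nilpotent rational endomorphism of $V$. The birational map $\tau_\varphi$ induced by $1+\varphi$ will be called a \emph{shear} along $\pi_i$. If $t$ is a local coordinate on the base and $w$ is a fibre coordinate vanishing on $C$, then
\begin{equation}\label{eq:shear}
\tau_\varphi(t,w)=\Big(t,\ \frac{w}{1+\varphi(t)w}\Big).
\end{equation}
Its inverse is $\tau_{-\varphi}$.

\begin{lemma}\label{lem:base}
Over the open set where $\varphi$ is regular, $\tau_\varphi$ is an automorphism which restricts to the identity on $2C$. There are finite subschemes $Z^+_\varphi,Z^-_\varphi\subseteq 2C$, supported at the poles of $\varphi$, such that $\tau_\varphi$ lifts to an isomorphism from the blow-up of $Z^+_\varphi$ to the blow-up of $Z^-_\varphi$.
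\end{lemma}

\begin{proof}
The first assertion follows from \eqref{eq:shear}. Near a pole, put $e=1/\varphi$. In homogeneous fibre coordinates $w=w_1/w_0$ and $w'=w'_1/w'_0$, the graph of $\tau_\varphi$ has equation
$$w_1'(ew_0+w_1)=ew_1w_0'.$$
Its first projection is the blow-up of the ideal $(w+e,ew)=(w+e,w^2)$. Its second projection is the blow-up of the ideal $(w'-e,ew')=(w'-e,w'^2)$.
\end{proof}

We call $\varphi$, and the shear $\tau_\varphi$, \emph{admissible} if $\varphi$ is regular at $q_1,q_2,q_3$, vanishes on $\pi_i(\Sigma)$, and vanishes to order at least $m+1$ on $\pi_i(\Sigma\cap C)$. An admissible shear fixes the fibre through each $P\in\Sigma$ pointwise and preserves $\pi_i$, so it defines an element of $J^m_P$. This element is trivial if $P\in C$. In general it depends only on the expansion of $\varphi$ up to order $m$ at $\pi_i(P)$.

By the Chinese remainder theorem, these expansions, with zero constant term, can be prescribed arbitrarily and independently at the points of $\Sigma\smallsetminus C$. At the same time, the poles of $\varphi$ can be made to avoid any given finite set.

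\begin{lemma}\label{lem:generate}
Let $P\in\Sigma\smallsetminus C$. The group $J^m_P$ is perfect, and it is generated by the jets of admissible shears along $\pi_1$, $\pi_2$ and $\pi_3$.
\end{lemma}

\begin{proof}
Let $\kappa$ be the residue field of $P$. For $n\geq2$, let $J^{(n)}\subseteq J^m_P$ be the subgroup of jets that are trivial modulo $\fm_P^n$. Then $J^m_P/J^{(2)}\simeq\SL_2(\kappa)$. For $2\leq n\leq m$, the quotient $J^{(n)}/J^{(n+1)}$ is the additive group $\mathfrak v_n$ of vector fields on $\kappa^2$ with homogeneous coefficients of degree $n$. The divergence gives an exact sequence of $\SL_2(\kappa)$-modules
\begin{equation}\label{eq:div}
0\longrightarrow\operatorname{Sym}^{n+1}\kappa^2\longrightarrow\mathfrak v_n\xrightarrow{\ \dv\ }\operatorname{Sym}^{n-1}\kappa^2\longrightarrow0 .
\end{equation}

For $r\geq1$, the module $\operatorname{Sym}^r\kappa^2$ is simple over $\Z[\SL_2(\kappa)]$. Indeed, let $u_h$ be the upper triangular unipotent matrix with entry $h$. Applying powers of $u_1-1$ shows that a nonzero stable subgroup contains a highest weight vector, and hence a lowest weight vector. Applying $(u_h-1)(u_1-1)^{r-1}$ to the latter, for all $h\in\kappa$, gives the whole highest weight line, whose translates span. In particular $\mathfrak v_n$ has no nonzero quotient with trivial action. Since $\SL_2(\kappa)$ is perfect, so is $J^m_P$.

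Let $G\subseteq J^m_P$ be generated by the admissible shears. As $P$ lies on no $\ell_{ij}$, any two of the $\pi_i$ are local coordinates at $P$. As $P\notin C$, the shears along $\pi_i$ realise all transvections in the direction of the fibre of $\pi_i$. Hence those along $\pi_1$ and $\pi_2$ already generate $\SL_2(\kappa)$. It follows that the image $G_n$ of $G\cap J^{(n)}$ in $\mathfrak v_n$ is stable under $\SL_2(\kappa)$.

A shear with $\varphi$ vanishing to order exactly $n$ at $\pi_i(P)$ gives a nonzero element of $G_n$ of divergence zero. So $G_n$ contains the kernel of $\dv$. By \eqref{eq:div}, it remains to find an element of $G_n$ with nonzero divergence, for $2\leq n\leq m$.

Let $\omega_{ij}$ be a rational $2$-form on $\PP^2$ with divisor $\ell_{ij}-2C$. On $\Bl_{q_i}\PP^2$ its divisor is a fibre of $\pi_i$ minus twice the section $C$. It is therefore a function of $t$ times $dt\wedge dw/w^2$, and it is preserved by the shears along $\pi_i$. By symmetry it is also preserved by those along $\pi_j$. For $\gamma\in J^{(2)}$, the linear term of $\gamma^*\omega_{12}/\omega_{12}$ is the divergence of the class of $\gamma$ in $\mathfrak v_2$.

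Let $\tau$ be an admissible shear along $\pi_3$ whose linear part at $P$ is nontrivial. The function $f=\omega_{12}/\omega_{13}$ is a coordinate on the base of $\pi_1$ and a unit at $P$. Hence
$$\tau^*\omega_{12}/\omega_{12}=\tau^*f/f$$
has a nonzero linear term. We cancel the linear part of $\tau$ by composing it with shears along $\pi_1$ and $\pi_2$, which preserve $\omega_{12}$. This gives an element of $G_2$ with nonzero divergence.

Finally, suppose that $n<m$ and that $\zeta\in G_n$ has nonzero divergence. Let $\eta\in G_2$ have divergence zero. Taking a commutator in $G$ shows that $[\eta,\zeta]\in G_{n+1}$, and $\dv[\eta,\zeta]=\eta(\dv\zeta)$. Since $\dv\zeta$ is a nonconstant polynomial in the coordinates $t_1,t_2$ of $\kappa^2$, this is nonzero for $\eta=t_1^2\partial_{t_2}$ or for $\eta=t_2^2\partial_{t_1}$. We conclude by induction.
\end{proof}

\subsection{Proofs}

\begin{proof}[Proof of Proposition \ref{prop:plane}]
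It suffices to realise finitely many generators of $\Gamma$. By Lemma \ref{lem:generate} and the independence of the expansions at different points, each generator is a product of commutators $h^{-1}g^{-1}hg$, where $g$ and $h$ are the jets of words in admissible shears. Let $\tau_{\varphi_1},\dots,\tau_{\varphi_r}$ be the letters of all these words $g$ and $h$, counting each occurrence separately. Without changing their jets on $\Sigma$, we may assume that the sets of poles of $\varphi_1,\dots,\varphi_r$ are pairwise disjoint in $C$.

For $\epsilon\in\{+,-\}^r$, put
$$
Z(\epsilon)=\{q_1,q_2,q_3\}\sqcup Z_{\varphi_1}^{\epsilon_1}\sqcup\dots\sqcup Z_{\varphi_r}^{\epsilon_r}\subseteq 2C,
\qquad N(\epsilon)=\Bl_{Z(\epsilon)}\PP^2 .
$$
By admissibility, $Z(\epsilon)$ is disjoint from $\Sigma$. Suppose that $\tau_{\varphi_l}$ is a shear along $\pi_i$. By Lemma \ref{lem:base}, it is an automorphism near the points $q_j$ with $j\neq i$ and near the schemes $Z^\pm_{\varphi_{l'}}$ with $l'\neq l$, and it restricts to the identity on all of them. Therefore, whenever $\epsilon_l=+$, it lifts to an isomorphism
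$$N(\epsilon)\xrightarrow{\ \sim\ }N(\epsilon'),$$
where $\epsilon'$ is obtained from $\epsilon$ by changing only the $l$-th sign.

Start from $\epsilon=(+,\dots,+)$. The word $g$ changes the signs of its own letters, and then $h$ changes the signs of its own letters. Next $g^{-1}$ and $h^{-1}$ restore them. Hence each commutator lifts to an automorphism of $N(+,\dots,+)$, and we take $Z=Z(+,\dots,+)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:jets}]
We first replace the line in $(*)$ by a conic. Choose a rational point $q$ on that line at which $\mu^{-1}$ is regular. Then $\mu^{-1}(q)=O$, so $q\notin\mu(M\smallsetminus\{O\})$. Choose a smooth conic $C$ through $q$ that avoids $\mu(\Sigma)$. In suitable coordinates, $q=(0:0:1)$ and $C$ is defined by $Q=xz-y^2$. The classical quintic transformation
$$
\nu=\big(xQ^2:\ yQ^2+x^3Q:\ zQ^2+2x^2yQ+x^5\big)
$$
is an automorphism of $\PP^2\smallsetminus C$. Its inverse is obtained by changing the signs of the terms $x^3Q$ and $2x^2yQ$. Both maps are regular away from $q$ and contract $C$ to $q$. Thus $\mu'=\nu\circ\mu$ is regular on $M\smallsetminus\{O\}$, is a local isomorphism at $\Sigma$, and sends $\Sigma$ outside $C$. Its inverse contracts $C$ to $O$.

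Let $\widetilde M\to M$ be a modification at $O$ that resolves $\mu'$. The strict transform $\widetilde C\subseteq\widetilde M$ of $C$ lies over $O$. Write $\widetilde M=\Bl_IM$ for an $\fm_O$-primary ideal $I$, and choose $m_0$ such that
$$\fm_O^{m_0+1}\subseteq\fm_O^2I .$$
Let $\gamma$ be a germ at $O$, over $\overline F$, with trivial $m_0$-jet. It preserves $I$, so it lifts to the blow-up. If $f,g\in I$, then on the chart where $g$ generates $I\cO_{\widetilde M}$ we have
$$\gamma^*(f/g)\equiv f/g \pmod{\fm_O^2\cO_{\widetilde M}}.$$
Hence $\gamma$ acts trivially on the subscheme defined by $\fm_O^2\cO_{\widetilde M}$, which contains $2\widetilde C$.

Now let $m$ and $\Gamma$ be given, and identify $\Sigma$ with $\mu'(\Sigma)$. The birational morphism $\widetilde M\to\PP^2$ is the blow-up of a finite subscheme $Z_0$, whose support $\Sigma_0$ is disjoint from $\Sigma$. Choose $m'\geq m$ such that $Z_0$ lies in the $m'$-th infinitesimal neighbourhood of $\Sigma_0$. Lift finitely many generators of $\Gamma$ to $J^{m'}_\Sigma$, extend them by the trivial jet on $\Sigma_0$, and apply Proposition \ref{prop:plane} to $\Sigma\cup\Sigma_0$.

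We obtain a finite subscheme $Z\subseteq2C$ disjoint from $\Sigma\cup\Sigma_0$, which we may regard as a subscheme of $2\widetilde C$. The resulting automorphisms of $\Bl_Z\PP^2$ preserve $Z_0$. They therefore lift to $\Bl_Z\widetilde M$, and to its minimal desingularisation $Y$. The morphism $Y\to M$ is a modification at $O$. A germ at $O$ with trivial $m_0$-jet acts trivially on $Z\subseteq 2\widetilde C$, so it lifts to $Y$ as well. Thus $Y\to M$ is $m_0$-determined.
\end{proof}

\section{Non-birational companions}
We first collect the geometry of the surfaces \eqref{eq:chatelet}, and then prove Theorems \ref{thm:precise} and \ref{thm:main}. At the end we explain in what sense dimension two is the smallest possible.

\subsection{Preliminaries}
Keep the notation of Theorem \ref{thm:precise}, and put
$$K_1=F(\alpha),\qquad K_2=F(\beta),\qquad K_3=F(\alpha\beta).$$
The points $\pm\alpha$, $c\pm\beta$ are distinct for every $c\in\Z$, since $\alpha\pm\beta\notin F$. We take for $S_c$ the usual smooth projective conic bundle over $\PP^1$. It is given by
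$$y^2-abz^2=(x^2-a)\big((x-c)^2-b\big)w^2$$
over the affine line, and its fibre coordinates near $x=\infty$ are $(y/x^2:z/x^2:w)$. The fibre at infinity is the conic $D\colon y^2-abz^2=w^2$. It is independent of $c$ and has a rational point.

\subsubsection{A birational invariant}
We use Iskovskikh's classification of links over a perfect field \cite[Theorems 2.5 and 2.6]{Isk96}, in the following form. Every birational map between geometrically rational conic bundles of Picard rank two and degree $K^2=4$ is a composition of isomorphisms of conic bundles and of links of two kinds:
\begin{enumerate}[(a)]
\item elementary transformations centred on smooth fibres;
\item the passage from one conic bundle structure to the other on a del Pezzo surface of degree four and Picard rank two.
\end{enumerate}
The next lemma is a standard consequence.

\begin{lemma}\label{lem:invariant}
Let $F'/F$ be an extension such that $K\otimes_FF'$ is a field. If $S_c$ and $S_{c'}$ are birational over $F'$, then $j(c)=j(c')$.
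\end{lemma}

\begin{proof}
Over $F'$, the degenerate fibres of $S_c$ lie over two closed points, with residue fields $F'(\alpha)$ and $F'(\beta)$. Neither field contains $\alpha\beta$, so the two components of each of these fibres are conjugate. Hence $S_{c,F'}$ has Picard rank two. Its degree is $8-4=4$. It is enough to check that both kinds of link preserve the $j$-invariant of the four geometric points under the degenerate fibres.

This is clear for (a). In case (b), the two fibre classes $f$ and $f'$ satisfy $f+f'=-K$ and $f\cdot f'=2$. Over an algebraic closure, the two fibrations therefore present the surface as a finite double cover of $\PP^1\times\PP^1$, branched along a smooth curve $E$ of bidegree $(2,2)$. The degenerate fibres of either fibration lie over the four branch points of the corresponding projection $E\to\PP^1$. Both $j$-invariants are thus equal to $j(E)$.
\end{proof}

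\subsubsection{Three contractions}
Let $S'_c$ be the blow-up of $S_c$ at the closed point $D\cap\{w=0\}$, which has degree two. The curve $D^\circ=D\smallsetminus\{w=0\}$ embeds in every $S'_c$. Over $K$, put
$$u=\frac{y+\alpha\beta z}{w},\qquad v=\frac{y-\alpha\beta z}{w},$$
so that
$$uv=(x-\alpha)(x+\alpha)(x-c-\beta)(x-c+\beta).$$
The divisor $w=0$ on $S_c$ consists of two disjoint sections $H_0$ and $H_\infty$, along which $u$ has a zero and a pole respectively. Each degenerate fibre has a component $u=0$, which meets $H_0$, and a component $v=0$, which meets $H_\infty$.

\begin{lemma}\label{lem:models}
For $i=1,2,3$, there are a smooth projective rational surface $M_i$ over $K_i$, a finite set $B_i$ of closed points of $M_i$, and modifications
$$\psi_{i,c}\colon S'_{c,K_i}\longrightarrow M_i\qquad(c\in\Z)$$
at $B_i$, with the following properties.
\begin{enumerate}[(i)]
\item At each $P\in B_i$, the modification $\psi_{i,0}$ is $1$-determined. There is a germ $n_P$ with unipotent linear part such that $n_P^c$ carries it to $\psi_{i,c}$ for all $c$.
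\item The morphism $\psi_{i,c}$ restricts to an embedding $D^\circ\to M_i\smallsetminus B_i$ that is independent of $c$. There are rational functions $s,\xi$ on $M_{i,K}$, which give local coordinates along $D^\circ$, such that
\begin{equation}\label{eq:coordinates}
\psi_{i,c}^*s=\frac1{x-e},\qquad \psi_{i,c}^*\xi=\frac u{G(x)}.
\end{equation}
Here $e\in\{0,c\}$, and $G$ is a monic quadratic polynomial, depending on $i$ and $c$, with roots in $\Z+\Z\alpha+\Z\beta$.
\item If $O\in D^\circ(K_i)$ and $\Sigma\subseteq(B_i\cup D^\circ)\smallsetminus\{O\}$ is a finite set of closed points, then $(M_i,O,\Sigma)$ satisfies $(*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The field $K_1$.} The functions
$$u_1=\frac u{x-c-\beta},\qquad v_1=\frac v{x-c+\beta}$$
are exchanged by $\Gal(K/K_1)$ and satisfy $u_1v_1=x^2-a$. Let $M_1$ be the quadric $UV=X^2-aW^2$ in $\PP^3$, with the $K_1$-structure for which $U$ and $V$ are conjugate. Put
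$$\psi_{1,c}=(U:V:X:W)=(u_1:v_1:x:1),$$
and let $B_1$ consist of the conjugate points $P_0=(0:1:0:0)$ and $P_\infty=(1:0:0:0)$.

The blow-up of $M_1$ at $B_1$ is a conic bundle over the line with coordinate $x=X/W$. It is obtained from $S_c$ by contracting the component $u=0$ over $x=c-\beta$ and the component $v=0$ over $x=c+\beta$. Its two exceptional curves are the images of $H_0$ and $H_\infty$. Hence $S'_c$ is obtained from $M_1$ by blowing up $P_0$ and $P_\infty$, and then the tangent directions
$$X/W\in\{c-\beta,\infty\}\ \text{ at }P_0,\qquad X/W\in\{c+\beta,\infty\}\ \text{ at }P_\infty .$$
In the charts $V=1$ and $U=1$, the pair $(X,W)$ is a system of local coordinates at these points. So (i) holds with $n_P(X,W)=(X+W,W)$.

Property (ii) holds with $s=W/X$ and $\xi=U/X$, for which $e=0$ and $G=x(x-c-\beta)$. For (iii), let $\mu$ be the projection from $O$. It is regular away from $O$, its inverse contracts a line to $O$, and it is a local isomorphism outside the two lines of the quadric through $O$. These lines meet the smooth conic $\{W=0\}=B_1\cup D^\circ$ only at $O$.

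\emph{The field $K_2$.} Exchange the roles of $\alpha$ and $\beta$, and use $x-c$ in place of $x$. This replaces $c$ by $-c$. The same argument applies, with $n_P(X,W)=(X-W,W)$, $e=c$ and $G=(x-c)(x-\alpha)$.

\emph{The field $K_3$.} The function $W=u/(x^2-a)$ is defined over $K_3$. The morphism $(x,W)\colon S'_c\to\PP^1\times\PP^1$ is the blow-up of the six points
$$(c\pm\beta,0),\quad(\infty,0),\quad(\pm\alpha,\infty),\quad(\infty,\infty).$$
Let $M_3$ be obtained from $\PP^1\times\PP^1$ by blowing up $(\infty,0)$ and contracting the strict transform of $\{W=0\}$. It is a $\PP^1$-bundle over the $W$-line, with fibre coordinate $X=xW$ for $W\neq\infty$. The contracted curve maps to the point $P_0=\{X=W=0\}$. Put
$$B_3=\{P_0,\ (\pm\alpha,\infty),\ (\infty,\infty)\}.$$
Then $S'_c$ is obtained from $M_3$ by blowing up $B_3$, and then the tangent directions $X/W\in\{c\pm\beta,\infty\}$ at $P_0$. So (i) holds with $n_{P_0}(X,W)=(X+W,W)$ and with the identity at the other points. Property (ii) holds with $s=1/x$ and $\xi=W$.

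For (iii), let $W_0\neq0,\infty$ be the value of $W$ at $O$, and put
$$\mu=(X':W:1),\qquad X'=\frac{(W-W_0)^3}{(W-W_0)X-1}.$$
On every fibre with $W\neq W_0$, the passage from $X$ to $X'$ is a M\"obius transformation. This includes the fibre $W=\infty$, where it reads $X'/W=1/x$. So $\mu$ is regular outside the fibre $W=W_0$, and there it is a local isomorphism away from the section $X=1/(W-W_0)$. On the fibre $W=W_0$ it is regular wherever $X$ is finite, that is, away from $O$.

This fibre and this section meet $D^\circ$ only at $O$. They also avoid $B_3$, because the section has $X\neq0$ at $W=0$ and $x=0$ at $W=\infty$. Finally, the formula
$$X=\frac1{W-W_0}+\frac{(W-W_0)^2}{X'}$$
shows that $\mu^{-1}$ contracts the line $W=W_0$ to $O$.
\end{proof}

Let $\overline\psi_{i,c}\colon S'_{c,K_i}\to\overline M_i$ be the conjugate of $\psi_{i,c}$ under $\Gal(K_i/F)$. It also has property (ii). For $i=1,2$, apply to \eqref{eq:coordinates} the automorphism of $K$ that changes the signs of both $\alpha$ and $\beta$, which fixes $u$. For $i=3$, use the inverse of the conjugate of $\xi$. Its pull-back is $(x^2-a)/v=u/((x-c)^2-b)$.

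\subsection{An infinite family of surfaces}
We now prove Theorem \ref{thm:precise}. Since $D\simeq\PP^1_F$, we can choose points
$$O_i\in D^\circ(K_i)\smallsetminus D^\circ(F)\qquad(i=1,2,3).$$
Together with their conjugates $\overline O_i$, they form a set $\Theta$ of six distinct geometric points. For $O\in\Theta$, we write $\psi_{O,c}$ for $\psi_{i,c}$ if $O=O_i$, and for $\overline\psi_{i,c}$ if $O=\overline O_i$. By Lemma \ref{lem:models}(ii), all six morphisms are local isomorphisms at all six points, and the images of these points do not depend on $c$.

Consider the following finite set of closed points of $M_i$:
$$\Sigma_i=B_i\cup(\Theta\smallsetminus\{O_i\}).$$
By Lemma \ref{lem:models}(iii), Proposition \ref{prop:jets} applies to $(M_i,O_i,\Sigma_i)$ over $K_i$. We fix once and for all an integer $m$ at least as large as the three resulting integers $m_0$.

\subsubsection{The groups of jets}
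For $c\in\Z$ and a geometric point $P$ of $\Sigma_i$, define a germ at $P$ by
\begin{equation}\label{eq:germs}
g_{c,P}=
\begin{cases}
n_P^c&\text{if }P\in B_i,\\[2pt]
\psi_{i,c}\circ\psi_{P,c}^{-1}\circ\psi_{P,0}\circ\psi_{i,0}^{-1}&\text{if }P\in\Theta\smallsetminus\{O_i\}.
\end{cases}
\end{equation}
This collection is compatible with the action of $\Gal(K/K_i)$. It therefore defines a germ at each closed point of $\Sigma_i$. Let $g_{i,c}$ be the tuple of their $m$-jets.

\begin{lemma}\label{lem:fg}
The elements $g_{i,c}$, for $c\in\Z$, belong to $J^m_{\Sigma_i}$ and generate a finitely generated subgroup $\Gamma_i$.
\end{lemma}

\begin{proof}
Let $R\subseteq K[[s]]^\times$ be the group generated by the elements $1+\theta s$ with $\theta\in\Z+\Z\alpha+\Z\beta$. For $n\in\Z$, the substitution $s\mapsto s/(1+ns)$ sends $1+\theta s$ to $(1+(\theta+n)s)/(1+ns)$, so it preserves $R$. Hence the transformations
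$$(s,\xi)\longmapsto\Big(\frac s{1+ns},\ \rho(s)\,\xi\Big),\qquad n\in\Z,\ \rho\in R,$$
form a group $\Lambda$. They fix the curve $s=0$ pointwise and have unipotent linear part at each of its points.

For each $l\geq1$, the coefficient of $s^l$ in $\log(1+\theta s)$ is $\pm\theta^l/l$. As $\theta$ varies, this stays in a finitely generated additive subgroup of $K$. So the image of $R$ modulo $s^{m+1}$ is a finitely generated abelian group. It follows that the $m$-jets of $\Lambda$ at any point of $s=0$ form a polycyclic group.

Let $P\in\Theta\smallsetminus\{O_i\}$. Let $(e,G)$ and $(e',G')$ be the data \eqref{eq:coordinates} for $\psi_{P,c}$ and $\psi_{i,c}$ respectively. In the corresponding coordinates,
$$
\psi_{i,c}\circ\psi_{P,c}^{-1}\colon\ (s,\xi)\longmapsto\Big(\frac s{1+(e-e')s},\ \frac{G(e+1/s)}{G'(e+1/s)}\,\xi\Big),
$$
which lies in $\Lambda$. Hence $g_{c,P}\in\Lambda$ for all $c$. At a point of $B_i$, the germs $g_{c,P}$ lie in the cyclic group generated by $n_P$. Thus all the $g_{i,c}$ have determinant one and lie in a fixed finite product of polycyclic groups. Every subgroup of such a product is finitely generated.
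\end{proof}

Proposition \ref{prop:jets} now gives an $m$-determined modification $Y_i\to M_i$ at $O_i$, defined over $K_i$. It also gives automorphisms $T_{i,c}$ of $Y_i$, for all $c\in\Z$, which fix the points of $\Sigma_i$ and induce $g_{i,c}$.

\subsubsection{The surfaces $X_c$}
The points $O_i$ and $\overline O_i$ form a closed point of $S'_c$. Its completed local ring is that of $S'_{c,K_i}$ at $O_i$, which $\psi_{i,c}$ identifies with $\widehat\cO_{M_i,O_i}$. Transport the modification $Y_i\to M_i$ by this identification. Doing so for $i=1,2,3$, we obtain a modification
$$X_c\longrightarrow S'_c$$
defined over $F$. The surface $X_c$ is smooth, projective and birational to $S_c$. Part (2) of Theorem \ref{thm:precise} is therefore Lemma \ref{lem:invariant}.

\subsubsection{The isomorphisms}
If $K\otimes_FF'$ is not a field, then one of the $K_i$ embeds in $F'$ over $F$. As $M_i$ is rational over $K_i$, it remains to prove that $X_0$ and $X_c$ are isomorphic over $K_i$, for every $i$ and every $c$.

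The composite $X_{c,K_i}\to S'_{c,K_i}\to M_i$ is a modification at $\{O_i\}\cup\Sigma_i$. At $O_i$ it is $Y_i$, by construction. So it factors through a modification
$$X_{c,K_i}\longrightarrow Y_i$$
at $\Sigma_i$. Write $\mathcal E_{c,P}$ for the part of this modification at a geometric point $P$ of $\Sigma_i$. We claim that $\mathcal E_{0,P}$ is $m$-determined and that
\begin{equation}\label{eq:transport}
\mathcal E_{c,P}=g_{c,P}(\mathcal E_{0,P}).
\end{equation}

For $P\in B_i$ this is Lemma \ref{lem:models}(i). For $P\in\Theta\smallsetminus\{O_i\}$, let $Y_P$ be the modification $Y_l\to M_l$ if $P=O_l$, and its conjugate if $P=\overline O_l$. It is $m$-determined and independent of $c$. By the definition of $X_c$, the modification $\mathcal E_{c,P}$ is the transport of $Y_P$ by $\psi_{i,c}\circ\psi_{P,c}^{-1}$. The claim now follows from \eqref{eq:germs}.

The automorphism $T_{i,c}$ of $Y_i$ has the same $m$-jet at $P$ as $g_{c,P}$. By \eqref{eq:transport}, it carries $\mathcal E_{0,P}$ to $\mathcal E_{c,P}$ for every $P$. Hence it lifts to an isomorphism $X_{0,K_i}\simeq X_{c,K_i}$. This proves part (1), and with it Theorem \ref{thm:precise}.\qed

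\subsection{Number fields}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Dirichlet's theorem, there are primes $a$ and $b$, unramified in $k$, with $a\equiv1\pmod 8$ and $b\equiv1\pmod{8a}$. Each quadratic subfield of $\Q(\sqrt a,\sqrt b)$ is ramified at $a$ or at $b$. Hence $K=k(\sqrt a,\sqrt b)$ has degree four over $k$.

The number $a$ is a square in $\mathbb R$, in $\Q_2$ and, by quadratic reciprocity, in $\Q_b$. The number $b$ is a square in $\Q_a$. At any other prime, one of $a$, $b$, $ab$ is a square, by multiplicativity of the Legendre symbol. So $K\otimes_kk_v$ is not a field for any place $v$.

Apply Theorem \ref{thm:precise} to $K/k$, and choose an infinite set $\mathcal I\subseteq\Z$ on which $j$ is injective. The surfaces $X_c$ with $c\in\mathcal I$ are companions of one another, are rational over every $k_v$, and are pairwise non-birational. They have $k$-points, coming from $D^\circ(k)$. This settles the case $d=2$.

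For $d>2$, let $A$ be an abelian variety of dimension $d-2$ over $k$. The products $X_c\times A$ are companions of one another. Suppose that there is a birational map $X_c\times A\dashrightarrow X_{c'}\times A$, with $c,c'\in\mathcal I$. A rational map from a geometrically rational surface to an abelian variety is constant. So this map and its inverse descend to mutually inverse birational self-maps of $A$. Since $X_{c'}$ is defined over $k$, passing to generic fibres shows that $X_c$ and $X_{c'}$ are birational over $k(A)$. As $K\otimes_kk(A)$ is a field, Theorem \ref{thm:precise}(2) gives $c=c'$.
\end{proof}

\begin{example}
Take $k=\Q$ and $(a,b)=(13,17)$, as in Section \ref{sec:chatelet}. For $c\geq11$ we have $c^2>30+6\sqrt{221}$, so the cross-ratio \eqref{eq:crossratio} lies in the interval $(1/2,1)$, and it increases strictly with $c$. The $j$-invariant is injective on that interval. Hence $X_{11},X_{12},X_{13},\dots$ are isomorphic over $\mathbb R$ and over every $\Q_p$, while their function fields are pairwise non-isomorphic.
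\end{example}

\subsection{The smallest possible dimension}\label{sec:minimal}
Let $X$ be a smooth projective curve over $k$. If its genus is not one, its automorphism group is linear algebraic, and $X$ has finitely many companions by \cite{BS64}.

Suppose that the genus is one. The same theorem leaves finitely many possibilities for the Jacobian $E$ of a companion. For each $E$, the class of a companion in $H^1(k,E)$ is locally trivial outside a fixed finite set of places, and it has finitely many possible localisations at each place of that set. So the companions give finitely many cosets of the Tate--Shafarevich group of $E$. Thus Theorem \ref{thm:main} cannot be extended to $d=1$ unless some elliptic curve over $k$ has an infinite Tate--Shafarevich group.

\end{document}
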